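\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Norm}{Norm}
\newcommand{\HH}{\mathbb H}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\mathfrak p}
\newcommand{\calO}{\mathcal O}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{On fields of definition of arithmetic hyperbolic reflection groups in dimensions at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Nikulin asked which number fields are fields of definition of arithmetic hyperbolic reflection groups. We prove that in dimensions $n\ge4$ every such field belongs to an explicit list of thirteen. In particular its degree is at most $3$, and this value is attained. The previous bound for the degree was $25$. The proof compares Siegel's formula for the density of mirrors with isoperimetric inequalities for the Coxeter polyhedron.
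\end{abstract}

\maketitle

\section{Introduction}

By a \emph{hyperbolic reflection group} we mean a discrete group of isometries of $\HH^n$ generated by the reflections in the facets of a polyhedron of finite volume. The arithmetic ones (see Section~\ref{sec:prelim}) fall into finitely many commensurability classes \cite{ABSW,Nik07}, and the central problem of the subject is to list these classes. Each class has a totally real \emph{field of definition}, so a classification has to begin by finding the fields and their degrees. This is a problem of Nikulin; see \cite{Lin} and the survey \cite{Bel16}.

Two methods have been applied to it. The first studies small subdiagrams of the Coxeter diagram. It gave Vinberg \cite{Vin84} a short list of candidate fields for $n\ge14$, and it was developed for all dimensions in a series of papers by Nikulin ending with \cite{Nik11}. The second uses the spectral gap of congruence groups. With it Belolipetsky and Linowitz \cite{BL} bounded the degree by $9$ for $n=3$, and Linowitz \cite{Lin} by $7$ for $n=2$. Combining the two methods gives the bound $25$ in every dimension \cite[Corollary~5.1]{BL}. Much better bounds are known for $n\ge4$ under a congruence hypothesis \cite{Bel11}, but without it the fields were far beyond the reach of enumeration.

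In this paper we show that for $n\ge4$ only thirteen fields can occur (Theorem~\ref{thm:main}), and that the largest degree is exactly $3$ (Corollary~\ref{cor:degree}). This settles the question about degrees in these dimensions. We do not determine which of the thirteen fields occur; four of them certainly do.

The proof uses neither of the methods above. We estimate the ratio of the boundary area of the Coxeter polyhedron to its volume in two ways. Siegel's formula expresses it by local densities and shows that it decays like a power of the discriminant of the field. Convexity and the absence of obtuse angles bound it from below. Outside our list only two quartic fields survive this comparison. One is removed by a second comparison, made inside the mirrors, and the other by Vinberg's algorithm \cite{Vin72}.

Several ingredients have precedents. Mass formulae were applied to reflective lattices over $\Q$, through the definite lattices at the cusps, in \cite{SW,Ess}. Comparing the covolume of the mirrors with that of the group is a familiar device for orthogonal modular varieties \cite{GHS,Ma}. The inequality $\Area(\partial P)>(n-1)\Vol(P)$ is classical; what we add are the refinements in Proposition~\ref{prop:iso}. Our normalization of the lattice is a form of Watson's reduction, class numbers are bounded through the Hilbert class field as in \cite{BL}, and non-reflectivity is detected by an infinite symmetry group as in \cite{Bug}. Invariants of small fields are quoted from the standard tables \cite{Voi,LMFDB}. The main inequalities are proved in Section~\ref{sec:main} and applied in Sections~\ref{sec:discr} and~\ref{sec:quartic}. The last section contains the cubic example and some consequences.

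\section{Preliminaries}\label{sec:prelim}

Let $k$ be a totally real field with ring of integers $\calO$, degree $d$, discriminant $D$, root discriminant $\delta=D^{1/d}$ and class number $h$. Let $h_2$ and $g$ be the orders of the class group and of the narrow class group modulo squares. The totally positive elements that generate squares of ideals form a group of order $g$ modulo squares \cite{Lem}, and $g\le2^{\lfloor d/2\rfloor}h_2$ by \cite{AF}.

A quadratic space $(V,Q)$ over $k$ of dimension $N=n+1$ is \emph{admissible} if it has signature $(n,1)$ at the identity embedding and is positive definite at the others. Put $b(x,y)=Q(x+y)-Q(x)-Q(y)$, and let $\Delta$ be the determinant of $b$ in some basis. By Vinberg \cite{Vin67}, a reflection group $\Gamma$ is \emph{arithmetic with field of definition $k$} if and only if it preserves an $\calO$-lattice in such a space.

From now on $n\ge4$ and $k\ne\Q$, so $\Gamma$ is cocompact. Let $L$ be maximal among the $\Gamma$-invariant lattices with $Q(L)\subset\calO$. A \emph{root} is a vector $x\in V$ with $Q(x)$ totally positive whose reflection preserves $L$. The mirrors of all roots cut $\HH^n$ into copies of a compact Coxeter polyhedron $P$. We put
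\[
\rho(P)=\Area(\partial P)/\Vol(P).
\]

Fix a prime $\p$ of norm $q$, with valuation $v$ and uniformizer $\varpi$, and let
\[
L'=\{x\in L_\p:\ Q(x)\in\p,\ b(x,L_\p)\subset\p\}.
\]
The vectors $x\in L'$ with $Q(x)\in\p^2$ and $b(x,L')\subset\p^2$ lie in $\varpi L_\p$, since otherwise dividing them by $\varpi$ would enlarge $L$. Hence in the two \emph{residue spaces} $(L_\p/L',Q)$ and $(L'/\varpi L_\p,\varpi^{-1}Q)$ no nonzero singular vector is orthogonal to the whole space. Their dimensions $(N_0,N_1)$ are the \emph{type} of $\p$. Replacing $(L_\p,Q)$ by $(L',\varpi^{-1}Q)$ interchanges them and does not change the group.

A primitive vector $x$ defines a reflection of $L_\p$ exactly when $b(x,L_\p)\subset Q(x)\calO_\p$. So, up to scalars, these vectors are the $x\in L_\p$ with $v(Q(x))=0$ and the $x\in L'$ with $v(Q(x))=1$. We say that they \emph{belong} to the first and to the second residue space, respectively.

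Splitting off modular sublattices gives
\begin{equation}\label{eq:split}
L_\p=M_0\perp M_1(\varpi)\perp R,
\end{equation}
where $M_i$ is even unimodular of rank $2\lfloor N_i/2\rfloor$, the symbol $(\varpi)$ denotes scaling of the form, and $R$ has rank at most $2$. If $N$ is odd, then $v(\det L_\p)=N_1+v(2)$. If $N$ is even, then $v(\det L_\p)\ge N_1$, and the inequality is strict when $q$ is even and $N_1$ is odd. The \emph{sign} $\chi$ of an even unimodular lattice is $1$ if it is hyperbolic and $-1$ otherwise.

We now state Siegel's formula. Put
\[
s_n=\frac{\Vol(S^{n-1})}{\Vol(S^n)},\qquad c_N=\frac{(2\pi)^{N/2}}{\Gamma(N/2)}.
\]
Let $V$ be admissible of any dimension $N\ge4$, and let $a\in k$ be totally positive. Let $X_\p=-X_\p$ be compact open subsets of the local quadrics $Q=a$, equal for almost all $\p$ to the points of the quadric in a fixed lattice. Let $X$ be the set of $x\in V$ lying in every $X_\p$. Set
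\[
m_\p=|\Delta|_\p^{1/2}\,|a|_\p^{1-N/2}\int_{X_\p}\frac{dx}{dQ},
\]
where $dx$ gives measure one to the $\calO_\p$-span of the chosen basis. This number does not depend on the basis or on the scaling of $Q$. If $M$ is the quotient of $\HH^n$ by a torsion-free arithmetic group preserving $X$, and $S\subset M$ is the image of the hyperplanes $x^\perp$, $x\in X$, then
\begin{equation}\label{eq:siegel}
\frac{2\Area(S)}{\Vol(M)}=s_n\,c_N^{\,d}\,D^{-n/2}\prod_\p m_\p .
\end{equation}
Indeed, $\mathrm{Spin}(V)$ and the stabilizer of a vector have Tamagawa number one and satisfy strong approximation, so the mean density of $X$ is the Tamagawa measure of the adelic quadric \cite{Sie,Weil}. A definite place contributes $c_Na^{N/2-1}|\Delta|^{-1/2}$ to this measure. At the identity place, the vectors whose hyperplanes pass within $\epsilon$ of a given point have measure asymptotic to $2\epsilon s_nc_Na^{N/2-1}|\Delta|^{-1/2}$. The mean number of such vectors in $X$ is asymptotic to $4\epsilon\Area(S)/\Vol(M)$. The product formula now gives \eqref{eq:siegel}.

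\section{Main theorem}\label{sec:main}

\begin{thm}\label{thm:main}
The field of definition of an arithmetic hyperbolic reflection group in dimension $n\ge4$ is one of the following: the field $\Q$; a quadratic field $\Q(\sqrt m)$ with $m\in\{2,3,5,6,7,13,17,21\}$; or a cubic field of discriminant $49$, $81$, $148$ or $229$.
\end{thm}

\begin{cor}\label{cor:degree}
The largest degree of the field of definition of an arithmetic hyperbolic reflection group in dimension $n\ge4$ is $3$.
\end{cor}

We begin with the lower bound for $\rho(P)$. Put
\[
\tau_4=3\cdot2^{1/4}>3.567,\qquad \tau_5=4\cdot2^{1/4}>4.756,\qquad \tau_n=n-1\quad(n\ge6).
\]

\begin{prop}\label{prop:iso}
Let $P\subset\HH^n$ be a compact convex polyhedron without obtuse dihedral angles. Then $\rho(P)>\tau_n$. If $n=4$, then moreover
\begin{equation}\label{eq:ridge}
\sum_F\Area(\partial F)>13\Vol(P),
\end{equation}
where $F$ runs over the facets of $P$.
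\end{prop}

\begin{proof}
Let $r$ be the distance from an interior point $o$, and let $u\in(0,1]$ be the outer normal component of $\nabla r$ on $\partial P$. The smooth radial field of divergence $1$ has length less than $1/(n-1)$. Hence
\begin{equation}\label{eq:flux}
(n-1)\Vol(P)<\int_{\partial P}u,
\end{equation}
which proves the claim for $n\ge6$.

On a facet $F$, let $s$ be the distance from the projection of $o$ to the hyperplane of $F$, and put $w=\sqrt{1-u^2}$. The trigonometry of right triangles gives
\[
\tanh s=w\tanh r,\qquad \partial_sr=w,\qquad \partial_su=-uw\coth r,\qquad u\le1/\cosh s .
\]
So the bounded field $Y=\tanh r\,(u^2-\frac12)\,\partial_s$ on $F$ has divergence
\[
\Phi=\frac{(n-2)(u^2-\frac12)}{w}-2u^2w+\frac{(u^2-\frac12)w}{\cosh^2r}.
\]
Note that $Y$ is $f(u)\tanh r$ times the tangential part of $\nabla r$, where $f(u)=(u^2-\frac12)/w$ is increasing.

At a point of a face of codimension two, project the unit vector pointing to $o$ onto the normal plane. The projection has length $\kappa\le1$ and divides the dihedral angle into parts $a_1,a_2$ with $a_1+a_2\le\pi/2$. The total flux of $Y$ out of the two adjacent facets at this point is
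\[
\kappa\tanh r\sum_{i=1}^2f(\kappa\sin a_i)\cos a_i\le\kappa\tanh r\,(\sin^2a_1+\sin^2a_2-1)\le0 .
\]
Therefore $\int_{\partial P}\Phi\le0$.

Let $n\in\{4,5\}$. Put $u_0=2^{-1/4}$, $\psi(u)=(2u^4-1)/w$ and $\lambda=1/\psi'(u_0)<0.114$. We claim that $u\le u_0+\lambda\Phi$. If $u^2\ge\frac12$, then $\Phi\ge\psi$. In this range $\psi$ is convex, because $w^5\psi''=12u^6-30u^4+22u^2-1>0$, and so $\psi\ge(u-u_0)/\lambda$. If $u^2\le\frac12$, then $-\Phi\le5(\frac12-u^2)+0.71$, and so $u-\lambda\Phi<0.8<u_0$. This proves the claim. Integrating it and using \eqref{eq:flux} gives $\rho(P)>(n-1)/u_0=\tau_n$.

Finally let $n=4$. With $t=\sinh s$, the field $t^{-2}(t-\arctan t)\,\partial_s$ on $F$ has divergence $1/\cosh s$ and length less than $0.23$. Hence $\int_Fu\le0.23\Area(\partial F)$, and \eqref{eq:ridge} follows from \eqref{eq:flux}.
\end{proof}

We turn to the upper bound. Let $m_\p(a)$ be the factor in \eqref{eq:siegel} for the set of roots with $Q=a$. For $i=0,1$ let $m_\p^i$ be its maximum over $v(a)\equiv i\pmod2$, divided by $|2|_\p^{1/2}$ if $N$ is odd.

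For $N=5$ we use some further notation. We write $x_\p$ for the number $m_\p^i$ of the odd-dimensional residue space and $y_\p$ for that of the even-dimensional one. The \emph{sign} $\chi$ of $\p$ is that of the lattice $M_i$ of the even-dimensional space, with $\chi=1$ if this lattice is zero. We call $\p$ \emph{exceptional} if its type is neither $(5,0)$ nor $(0,5)$.

\begin{lem}\label{lem:local}
If $N=5$, then $x_\p$ and $y_\p$ are bounded as follows, up to interchanging $N_0$ and $N_1$:
\[
\begin{array}{c|c|c|c}
\text{type}& x_\p\ (q\text{ odd})& x_\p\ (q\text{ even})& y_\p\\\hline
\rule{0pt}{2.6ex}(5,0)&1+q^{-2}&1+q^{-3}&0\\
(4,1),\ \chi=1&2q^{-2}&q^{-2}(1+q^{-1})&q^{-1/2}(1-q^{-2})\\
(4,1),\ \chi=-1&2q^{-2}&q^{-2}(1+q^{-2})&q^{-1/2}(1+q^{-2})\\
(3,2)&q^{-1}(1+q^{-1})&q^{-1}(1+q^{-2})&q^{-3/2}(1-\chi q^{-1})
\end{array}
\]
If $N\ge6$, then $m_\p^0+m_\p^1\le1+q^{-3}$. If $N=6$ and $N_1$ is odd, this sum is at most $0.77$, and at most $0.31$ when $q\ge11$.
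\end{lem}

\begin{proof}
For a local lattice $M$, let $\omega_M(c)$ be the density at $c$ of the image of Haar probability measure under $Q$. For a unit $a$ we have $m_\p(a)=|\det L_\p|_\p^{1/2}\omega_{L_\p}(a)$. The case of odd valuation follows by interchanging $N_0$ and $N_1$.

Let $M$ be even unimodular of rank $2r>0$ and sign $\chi$, and let $Q$ be integral on $M'$. Counting points modulo $\p$ and applying Hensel's lemma gives
\begin{equation}\label{eq:rec}
\omega_{M\perp M'(\varpi)}(c)=
\begin{cases}
1-\chi q^{-r},& v(c)=0,\\
(1-\chi q^{-r})(1+\chi q^{1-r})+q^{1-2r}\omega_{M'\perp M(\varpi)}(c/\varpi),& v(c)>0.
\end{cases}
\end{equation}
In particular,
\begin{equation}\label{eq:unimod}
\omega_M(c)=(1-\chi q^{-r})\sum_{j=0}^{v(c)}(\chi q^{1-r})^j .
\end{equation}
Thus $\omega_{L_\p}(a)=1-\chi q^{-r}$ if $N_0=2r>0$, where $\chi$ is the sign of $M_0$. If $N_0=2r+1$ and $q$ is odd, the same count gives $1\pm q^{-r}$, and the sign changes when $a$ is multiplied by a non-residue.

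Let $N_0=2r+1$ and let $q$ be even. Modulo $\p$, the form on the summand $R$ of \eqref{eq:split} is the square of a nonzero linear form, so $a-Q(z)\in\p$ with probability $1/q$ for $z\in R$. Averaging \eqref{eq:rec} over $z$ gives
\[
\omega_{L_\p}(a)\le1-q^{-2r}+q^{-2r}S,\qquad S=\sup_c\,\omega_{M_1\perp M_0(\varpi)}(c),
\]
and this also holds for $r=0$. The ranks of $M_0$ and $M_1$ add up to at least $4$. If $M_1=0$, then $S\le q+1$ by \eqref{eq:unimod}. If $M_0=0$, then $S\le1+q^{-1}$, and $S\le1+q^{-2}$ when $M_1$ has sign $-1$. Otherwise $S\le2$, by \eqref{eq:rec} and induction on $v(c)$.

These bounds and the value of $v(\det L_\p)$ give the table. For $N\ge6$ we may assume that $N_0\ge N_1$. The case $N_1=0$ is immediate. For $N_1>0$, the sum $m_\p^0+m_\p^1$ is at most
\[
\begin{array}{ll}
q^{-1/2}(1+q^{-2})+2q^{-5/2}&(N_1=1,\ q\text{ odd}),\\
q^{-1/2}(1+q^{-3})+q^{-5/2}(1+q^{-1})&(N_1=1,\ q\text{ even}),\\
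q^{-1}(1+q^{-2})+q^{-2}(1+q^{-1})&(N_1=2),\\
2q^{-3/2}(1+q^{-1})&(N_1\ge3).
\end{array}
\]
There is a further factor $q^{-1/2}$ if $N$ and $q$ are even and $N_1$ is odd. The remaining assertions follow.
\end{proof}

For $N=5$ put $\theta_\p=(1-q^{-2})(x_\p+y_\p)$. The table shows that $\theta_\p\le1$ always, and that $\theta_\p\le0.9$ if $q=2$. For exceptional $\p$ it gives
\begin{equation}\label{eq:theta}
\begin{array}{c|cccc}
&q\ge3&q\ge9&q\ge11&q\ge11,\ \chi=1\\\hline
\rule{0pt}{2.4ex}\theta_\p\le&0.77&0.36&0.32&0.313
\end{array}
\end{equation}

Put $\gamma_N=c_N$ for even $N$ and $\gamma_N=c_N/\sqrt2$ for odd $N$, and define
\[
U_4=\frac34\Big(\frac{16\pi^2}3\Big)^{d}\,\frac{g\,\zeta_k(2)}{D^2},\qquad
U_n=s_n\gamma_N^{\,d}\,\frac{g\,\zeta_k(3)}{D^{n/2}}\quad(n\ge5).
\]
Here $s_4=3/4$, $\gamma_5=16\pi^2/3$, $s_5=8/(3\pi)$ and $\gamma_6=4\pi^3$.

\begin{prop}\label{prop:main}
We have $\tau_n<\rho(P)\le U_n$. If $n=4$, then $\rho(P)\le U_4\prod_\p\theta_\p$.
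\end{prop}

\begin{proof}
Each mirror determines a totally positive square class $a$ and a pair of roots $\pm x$ with $Q(x)=a$. So $\rho(P)$ is the sum of the right-hand sides of \eqref{eq:siegel} over all classes $a$. At most $g$ classes have prescribed parities of valuation at all primes. Hence
\[
\rho(P)\le s_n\gamma_N^{\,d}D^{-n/2}g\prod_\p(m_\p^0+m_\p^1).
\]
Now apply Lemma~\ref{lem:local} and Proposition~\ref{prop:iso}.
\end{proof}

For $n=4$ we shall also use two consequences of Hilbert reciprocity.
\begin{itemize}
\item[(R1)] \emph{The number of primes of sign $-1$ is congruent to $d$ modulo $2$.} These are the primes where $V$ has Witt index one. The even Clifford algebra of $V$ ramifies exactly at them and at all real places.
\item[(R2)] \emph{Suppose that $k(\sqrt{-3})/k$ is unramified at all finite primes. Then every root belongs to the even-dimensional residue space at an odd number of the primes inert in $k(\sqrt{-3})$.} A root with $Q=a$ belongs to that space exactly when $v(a\Delta/2)$ is odd. The element $a\Delta/2$ is negative at exactly one real place, and we apply reciprocity to the symbol $(a\Delta/2,-3)$.
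\end{itemize}

\section{Discriminant bounds and class numbers}\label{sec:discr}

In this section we reduce Theorem~\ref{thm:main} to two cases.

\begin{prop}\label{prop:reduce}
Suppose that $k$ is not listed in Theorem~\ref{thm:main}. Then $n=4$, $d=4$, and one of the following holds:
\begin{itemize}
\item[(a)] $D=725$, and there are no exceptional primes;
\item[(b)] $D=1125$, and the prime $\p_5$ of norm $5$ is the only exceptional prime. It has type $(4,1)$ or $(1,4)$ and sign $1$, and every root belongs to its four-dimensional residue space.
\end{itemize}
\end{prop}

\begin{proof}
We have $D\ge29$, $169$, $725$ for $d=2,3,4$ respectively, and $\delta>6.8$ for $d\ge5$. The sequences $s_n/(n-1)$ and $c_{N+1}/c_N$ decrease, and $c_7/c_6<1.51$. Therefore
\begin{equation}\label{eq:compare}
\frac{U_5/\tau_5}{U_4/\tau_4}\le\frac{8}{3\pi}\,\frac{(3\pi/4)^d}{\sqrt D}<1,\qquad
\frac{U_n/\tau_n}{U_5/\tau_5}\le1.06\,\frac{1.51^d}{\sqrt D}<1\quad(n\ge6).
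\end{equation}
So $U_4>\tau_4$, whatever the value of $n$. That is,
\begin{equation}\label{eq:basic}
D^2<0.2103\cdot52.638^d\,g\,\zeta_k(2)\le0.2103\cdot86.6^d\,g .
\end{equation}

We first bound the degree and the class number. Let $d\ge3$. From \eqref{eq:basic} and $g\le2^{d/2}h_2$ we get
\begin{equation}\label{eq:delta}
\delta^2<122.5\,(0.2103\,h_2)^{1/d}.
\end{equation}
Minkowski's bound gives $h\le(d!\,d^{-d}\sqrt D)^{3/2}\zeta(3/2)^d\le2D^{3/4}$, and hence $\delta<46.9$.

The Hilbert class field of $k$ is totally real, of degree $hd$ and root discriminant $\delta$. Odlyzko \cite{Odl} proved that a totally real field of degree $m$ has discriminant greater than $58.6^me^{-70}$. Thus $hd<315$ and $h_2\le64$, and \eqref{eq:delta} gives $\delta<17.1$. Repeating the argument gives $hd<57$, $h_2\le16$ and $\delta<13.6$.

Voight \cite{Voi} listed all totally real fields of root discriminant at most $14$. They have degree at most $9$. The least root discriminants in degrees $7$, $8$, $9$ exceed $11$, $11.3$, $12.8$. So $hd\le9$ and $h_2\le2$, whence $\delta<11.07$ and $hd\le7$. If $d=7$, then $h=1$ and \eqref{eq:delta} gives $\delta<10$, which is impossible. We conclude that $d\le6$, that $h=1$ if $d\ge4$, and that $h\le2$ if $d=3$.

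Next we go through the degrees, using \eqref{eq:basic} and the tables.
\begin{itemize}
\item If $d=6$, then $g\le8$ and $D<843000$. These fields have $\zeta_k(2)<3/2$. Hence $D<232000$, which is less than the minimal discriminant $300125$.
\item If $d=5$, then $g\le4$ and $D<64100$. These fields also have $\zeta_k(2)<3/2$. Hence $D<22600$, so $D=14641$. This field has $g=1$ and violates \eqref{eq:basic}.
\item If $d=4$, then $g\le4$ and $D<6900$. These fields have $\zeta_k(2)<2$, so $D<3600$.
\item If $d=3$, then $g\le4$ and $D<740$. These fields have $h=1$, so $g\le2$ and $D<523$.
\item If $d=2$, then $D<39.8\sqrt g$, where $g=2^{t-1}$ and $t$ is the number of primes dividing $D$.
\end{itemize}
The fields that remain are shown below, with upper bounds for $g$, $\zeta_k(2)$ and $U_4$.
\[
\begin{array}{c|ccccccc|cccc}
&\multicolumn{7}{c|}{d=2}&\multicolumn{4}{c}{d=3}\\
D&29&33&37&40&44&56&60&169&257&316&321\text{--}473\\\hline
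g&1&2&1&2&2&2&4&1&2&1&2\\
\zeta_k(2)&1.25&2.06&1.45&1.80&1.56&1.56&1.68&1.17&1.25&1.83&1.6\\
U_4&3.09&7.87&2.21&4.68&3.35&2.07&3.88&4.49&4.15&2.01&3.40
\end{array}
\]
\[
\begin{array}{c|ccccc}
D\ (d=4)&725&1125&1600,\ 1957,\ 2048&2000&2225\text{--}2777\\\hline
g&1&2&1&2&2\\
\zeta_k(2)&1.037&1.073&1.39&1.14&1.39\\
U_4&11.36&9.77&3.13&3.29&3.24
\end{array}
\]
Only $D=33$, $40$, $60$, $169$, $257$, $725$ and $1125$ can satisfy $U_4>\tau_4$.

\smallskip
\emph{Dimensions $n\ge5$.} Since $\zeta_k(3)\le\zeta_k(2)^{1/2}$, the values of $U_5$ for these seven fields are less than
\[
6.0,\quad3.5,\quad2.5,\quad4.72,\quad3.5,\quad14.5,\quad9.9 .
\]
Together with \eqref{eq:compare}, this excludes $n\ge6$. For $n=5$ it leaves $D=33$, $725$ and $1125$.

In these cases $l=k(\sqrt{-\Delta})$ has an odd number $d-1$ of complex places, and $D$ is odd. By Stickelberger's congruence, the relative discriminant of $l/k$ has norm $0$ or $3$ modulo $4$. So $l/k$ ramifies at a prime with $q$ even or $q\equiv3\pmod4$. At this prime $N_1$ is odd, by \eqref{eq:split}, and $q\ge11$ if $D=725$ or $1125$. Lemma~\ref{lem:local} gives $\rho(P)<6.0\cdot0.77$ for $D=33$ and $\rho(P)<14.5\cdot0.31$ in the other two cases. Both numbers are less than $\tau_5$.

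\smallskip
\emph{Dimension $n=4$.} We use \eqref{eq:theta} and the inequality $\rho(P)>3.567$.

For $D=60$ there is a prime of norm $2$, so $\rho(P)<3.88\cdot0.9<3.5$. For $D=169$ and $257$ there is no prime of norm $2$, and by (R1) some prime is exceptional. So $\rho(P)<4.49\cdot0.77<3.5$.

For $D=40$ there is one prime of norm $2$ and there are two of norm $3$. If one of the latter is exceptional, then $\rho(P)<4.68\cdot0.9\cdot0.77<3.3$. Otherwise we use that the classes with given parities come in pairs $a,2a$, and that $2$ is a non-residue at both primes. Their local factors, summed over such a pair, are
\[
(1+\tfrac{\epsilon}9)(1+\tfrac{\epsilon'}9)+(1-\tfrac{\epsilon}9)(1-\tfrac{\epsilon'}9)\le2\cdot\tfrac{82}{81},\qquad \epsilon,\epsilon'=\pm1 .
\]
This replaces the factor $2(9/8)^2$ in $U_4$. So $\rho(P)<4.68\cdot0.9\cdot0.8<3.4$.

For $D=33$ the primes have norms $2,2,3$ and at least $11$. No prime of norm at least $11$ is exceptional, since $7.87\cdot0.32<3$. The extension $k(\sqrt{-3})/k$ is unramified at all finite primes. The primes $\p,\p'$ of norm $2$ are inert in it, and the prime of norm $3$ splits. By (R2), we may replace $\theta_\p\theta_{\p'}$ by $\frac9{16}(x_\p y_{\p'}+x_{\p'}y_\p)$. The pair $\frac34(x_\p,y_\p)$ is bounded by
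\[
(0.844,0),\quad(0.282,0.398),\quad(0.235,0.663),\quad(0.469,0.398)
\]
in the four rows of the table in Lemma~\ref{lem:local}. So the new factor is less than $0.41$, unless one prime is in the first row and the other in the third. In that case it is less than $0.56$, and (R1) forces the prime of norm $3$ to be exceptional, which gives a further factor $0.77$. In all cases $\rho(P)<7.87\cdot0.44<3.5$.

For $D=725$ all primes have norm at least $11$. Two exceptional primes are impossible, since $11.36\cdot0.32^2<2$. A single one has sign $1$ by (R1), and then $\rho(P)<11.36\cdot0.313<3.56$. This gives (a).

For $D=1125$ we have $k=\Q(\cos\frac{2\pi}{15})$, and (R2) applies. All primes other than $\p_5$ have norm at least $9$. They are not exceptional, since $9.77\cdot0.36<3.52$. By (R2), $\p_5$ is exceptional and every root belongs to its even-dimensional residue space. This space is not two-dimensional, since that would give $\rho(P)<9.77\cdot0.11$. The sign is $1$ by (R1). This gives (b).
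\end{proof}

\section{The two quartic fields}\label{sec:quartic}

The next two propositions complete the proof of Theorem~\ref{thm:main}.

\begin{prop}
Case {\rm(b)} of Proposition~\ref{prop:reduce} does not occur.
\end{prop}

\begin{proof}
No root belongs to the one-dimensional residue space at $\p_5$, so
\begin{equation}\label{eq:rho1125}
\rho(P)<9.77\cdot5^{-1/2}(24/25)^2<4.03 .
\end{equation}
We shall show that $\sum_F\Area(\partial F)<3.15\Area(\partial P)$. Since $3.15\cdot4.03<13$, this contradicts \eqref{eq:ridge}.

Rescale $Q$ so that some root has $Q=1$. After the local interchanges and rescalings described in Section~\ref{sec:prelim}, we may assume that $\p_5$ has type $(4,1)$ and all other primes have type $(5,0)$. As $h=1$, the roots may be taken in $L$, with $Q\in\{1,\varepsilon\}$. Here $\varepsilon$ is a totally positive unit in the square class of $3$, so it is a non-residue modulo $\p_5$. Compute $\Delta$ in a basis of $L$.

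Fix a root $x$, and put $a=Q(x)$ and $L_x=L\cap x^\perp$. The element $a\Delta/2$ has norm $-5$, and $2$ is inert in $k$. So $a\Delta/2$ is not a square modulo $4$. It follows that $b(x,L)\not\subset2\calO$: otherwise $x$ would split off at $2$ with an even unimodular complement, whose determinant is a square modulo $4$. Hence $\det L_x$ generates the ideal $4\p_5$.

The mirror $x^\perp$ is tiled by copies of facets of $P$. Each wall of this tiling is cut out by a root $y$ whose mirror meets $x^\perp$ at an angle $\pi/m$. Put $a'=Q(y)$ and $t=b(x,y)$, so that $t^2=4aa'\cos^2(\pi/m)$. As $t\in k$, we have $m\in\{2,3,5,6,10,15,30\}$. For $m=2$ both values of $a'$ are possible. For $m>2$ the value of $a'$ is determined, $t$ is prime to $2$, and we fix its sign.

Apply \eqref{eq:siegel}, with $N=4$, to the projections of these $y$ to $x^\perp$. They have $Q=a'\sin^2(\pi/m)$, and they form a set invariant under $-1$. For given $m$ and $a'$, the contribution to the ratio of boundary area to volume of the tiles is therefore at most
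\[
\frac2\pi\cdot\frac{(4\pi^2)^4}{1125^{3/2}\cdot16\sqrt5}\,\Norm\Big(\sin^2\frac\pi m\Big)\prod_\p\omega_\p
\le1.146\,\Norm\Big(\sin^2\frac\pi m\Big)\prod_\p\omega_\p .
\]
Here $\omega_\p$ is the density of $Q=a'$ on $\{y\in L_\p:b(x,y)=t\}$. The norm equals $1$, $81/256$ and $25/256$ for $m=2,3,5$, and $1/256$ for the other four values of $m$. It remains to bound $\omega_\p$.

At an odd prime $\p\ne\p_5$ the lattice $L_x$ is unimodular. By \eqref{eq:unimod}, $\omega_\p\le1+q^{-2}$, except that for $m=3$ and $q=9$ we only have $\omega_\p\le10/9$. The product of the numbers $1+q^{-2}$ over these primes is less than $1.031$.

At $\p_5$ the lattice $L_x$ has type $(3,1)$. For $m=2,3$ we get $\omega_\p=1\pm\frac15$, and the two values of $a'$ for $m=2$ give opposite signs. For every $m$ we have $\omega_\p\le2$. This is because $L_x$ has a summand which is a unit multiple of the norm form of a ramified quadratic extension, and that form has density at most $2$ everywhere.

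At the prime $2$, where $q=16$, suppose first that $t$ is a unit. Then $Q$ has no critical point modulo $2$ on the hyperplane $b(x,y)=t$. Translation by the radical of $b$ modulo $2$ shows that its values are equidistributed, so $\omega_\p=1$.

Suppose next that $t=0$. Then $L_x=M\perp R$ at $2$, where $M$ is even unimodular of rank $2$. The binary form on $R$ is primitive, and its discriminant is $4$ times a unit which is not a square modulo $4$. So $R$ is again a unit multiple of a ramified norm form. For $z\in R$, the probability that $v(a'-Q(z))\ge j$ is thus $1/q$ for $j=1$ and at most $2q^{-j}$ for $j\ge2$. By \eqref{eq:unimod},
\[
\omega_\p\le(1-\chi/q)\Big(1+\chi/q+2\sum_{j\ge2}q^{-j}\Big)<1.005 .
\]

Adding the contributions, we find that in every mirror the ratio is less than
\[
1.146\cdot1.031\Big(2\cdot1.005+\frac{81}{256}\cdot\frac65\cdot\frac{10}9+2\cdot\frac{25+4}{256}\Big)<3.15 .
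\]
Summing over the mirrors in a compact manifold tiled by copies of $P$ gives the required inequality.
\end{proof}

\begin{prop}
Case {\rm(a)} of Proposition~\ref{prop:reduce} does not occur.
\end{prop}

\begin{proof}
Let $\phi=(1+\sqrt5)/2$. Up to automorphisms, the field of discriminant $725$ has two real embeddings. We describe them, together with a unit $\varepsilon$ that is positive only at the identity embedding:
\begin{align*}
\text{(I)}\quad&\calO=\Z[\phi,\alpha],&\alpha^2&=\phi\alpha+1,&\alpha&=2.09529\ldots,&\varepsilon&=\alpha-1;\\
\text{(II)}\quad&\calO=\Z[\phi,\beta],&\beta^2&=\phi^{-1}\beta+1,&\beta&=1.35567\ldots,&\varepsilon&=\beta-1.
\end{align*}
The narrow class number is one. So we may rescale $Q$ to give every prime type $(5,0)$, and then $\Delta/2=-\varepsilon$ up to the square of a unit. Each $L_\p$ is the sum of two hyperbolic planes and a lattice of rank one, so the genus of $L$ is determined. The local spinor norms contain all units, and by strong approximation the genus has one class. Hence
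\[
L=\Lambda\oplus\calO,\qquad Q(z,m)=Q(z)-\varepsilon m^2,
\]
where $\Lambda$ is the root lattice $H_4$ over $\calO$. It has a basis $r_1,\dots,r_4$ with $Q(r_i)=1$, $b(r_1,r_2)=-\phi$, $b(r_2,r_3)=b(r_3,r_4)=-1$, and all other products zero. The roots of $L$ may be taken to be the vectors with $Q=1$.

The lattice $\Lambda$ is unimodular. We describe $z\in\Lambda$ by the coordinates $[n_1,\dots,n_4]$, where $n_i=-b(z,r_i)$. In these coordinates $b$ has the matrix
\[
\phi^4\begin{pmatrix}4&3\phi&2\phi&\phi\\3\phi&6&4&2\\2\phi&4&6-2\phi&3-\phi\\\phi&2&3-\phi&4-2\phi\end{pmatrix}.
\]
The lattice $\Lambda$ is also the icosian order over $\calO$ with its reduced norm. Since $\zeta_k(-1)=2/15$, Eichler's mass formula gives mass $1/60$, so this order has class number one. Therefore a totally positive $\nu\in\calO$ is represented exactly $120\sum_{\mathfrak a\mid\nu}\Norm(\mathfrak a)$ times by $\Lambda$.

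We run Vinberg's algorithm \cite{Vin72} from the point $(0,1)$. The first simple roots are $r_1,\dots,r_4$. One then considers the roots $(z,m)$ with all $n_i\ge0$, in order of increasing $m>0$. Such a root is simple if and only if it has non-positive product with all the earlier simple roots.

The element $\nu=Q(z)=1+\varepsilon m^2$ is totally positive, which bounds the other three conjugates of $m$. Write $m=A+B\alpha$ or $m=A+B\beta$ with $A,B\in\Z[\phi]$. For $m<15.51$ in case (I) the bounds leave eight values of $B$, and for $m<17.34$ in case (II) they leave six. Checking these gives exactly the values of $m$ in the following table.
\[
\begin{array}{c|c|c|l}
&m&\Norm(\nu)&z\ \text{(size of its orbit under the Weyl group of }H_4)\\\hline
\rule{0pt}{2.5ex}\text{(I)}&\alpha+1&1&e_5:[0,0,0,\alpha]\ (120)\\
&\alpha(\alpha+1)&11&[0,0,1,\alpha^2-2]\ (1440)\\
&\phi\alpha(\alpha+1)&61&e_6:[0,\alpha,0,1]\ (3600),\quad[\phi^{-1},0,0,\phi^2\alpha]\ (2400),\\
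&&&[0,0,\alpha,\phi+\phi^{-1}\alpha]\ (1440)\\
&\phi(\alpha+1)^2&&e_8:[\alpha^2,0,0,0]\\\hline
\rule{0pt}{2.5ex}\text{(II)}&\phi^2(\beta+1)&1&e_5:[0,0,0,\beta+1]\ (120)\\
&\phi^2(\beta+1)^2&16&e_6:[\beta+1,0,0,0]\ (600),\quad[0,0,1,\phi^2\beta]\ (1440)\\
&3\phi+1+2\phi^3\beta&&e_7:[1,0,\phi\beta,0]
\end{array}
\]
Apart from the last value of $m$ in each case, the orbit sizes add up to the number of representations of $\nu$. So these rows list all solutions. The unnamed vectors have positive product with $e_5$. The named ones have the non-positive products given below, and so they are simple roots.

We use the following standard fact. Suppose that an automorphism of $L$ maps a set of simple roots, which spans $V$ and has connected diagram, to simple roots. Then it preserves $P$. Indeed, the Perron--Frobenius combination of such a set has negative product with every simple root, so it is an interior point of $P$, and the same holds for its image.

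\smallskip
\emph{Case} (I). We have $b(e_5,e_6)=0$, $b(e_5,e_8)=-\alpha-1$ and $b(e_6,e_8)=-\phi$. The vectors $r_1,\dots,r_4,e_6$ form a basis of $L$. Comparing Gram matrices shows that
\[
\sigma:\quad r_1\leftrightarrow e_8,\quad r_2\leftrightarrow e_6,\quad r_3\leftrightarrow r_4
\]
is an automorphism of $L$, and hence a symmetry of $P$. The simple root $e_7=\sigma(e_5)$ has $z=[\alpha+1,0,\alpha,0]$ and $m=\phi^2\alpha(\alpha+1)$. It is orthogonal to $e_6$ and $e_8$, and $b(e_5,e_7)=-\phi$. So the permutation
\[
\sigma':\quad r_2\leftrightarrow r_3,\quad e_6\leftrightarrow e_7,\quad e_5\leftrightarrow e_8
\]
preserves products. These six roots generate $L$, because the Gram determinant of $e_6,r_2,r_3,e_7,e_5$ is $-2\varepsilon\phi^{-4}(2\phi-\alpha)^2$, which is twice a unit. Thus $\sigma'$ is a symmetry of $P$ as well. The six roots satisfy
\begin{equation}\label{eq:rel1}
e_6+e_7+\alpha(r_2+r_3)-(1+\alpha^{-1})(e_5+e_8)=0 .
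\end{equation}

\emph{Case} (II). We have $b(e_5,e_6)=-\phi\beta$, $b(e_5,e_7)=-1$ and $b(e_6,e_7)=0$. The vectors $r_1,\dots,r_4,e_5$ form a basis of $L$, and
\[
\sigma:\quad r_1\leftrightarrow r_2,\quad r_3\leftrightarrow e_7,\quad r_4\leftrightarrow e_5
\]
is a symmetry of $P$. The simple root $e_8=\sigma(e_6)$ has $z=[0,\beta+1,0,\phi\beta]$ and $m=2\phi^3+\phi^5\beta$. It is orthogonal to $e_5$ and $e_7$, and $b(e_6,e_8)=-1$. So the permutation
\[
\sigma':\quad r_1\leftrightarrow e_6,\quad r_3\leftrightarrow r_4,\quad e_7\leftrightarrow e_8
\]
preserves products. The Gram determinant of $r_1,e_7,r_3,r_4,e_8$ is $2(w^2-7w+9)$ with $w=\phi^2\beta^2$, and $w^2-7w+9$ has norm $-1$. So $\sigma'$ is again a symmetry of $P$. The six roots that it permutes satisfy
\begin{equation}\label{eq:rel2}
r_1+e_6-\varepsilon(e_7+e_8)-\varepsilon\phi\beta(r_3+r_4)=0 .
\end{equation}

Since $P$ is compact, its symmetry group is finite and fixes an interior point $p$. In both cases the six roots in the relation lie in one orbit of $\langle\sigma,\sigma'\rangle$. So they all have the same nonzero product with $p$, and the coefficients of the relation must add up to zero. But their sum is $2\phi$ in \eqref{eq:rel1}, and it is $2-2\varepsilon(1+\phi\beta)=-0.27\ldots$ in \eqref{eq:rel2}. This contradiction proves the proposition.
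\end{proof}

\section{Degree bounds in all dimensions}\label{sec:dim}

To finish the proof of Corollary~\ref{cor:degree} we need an example of degree $3$. Reflection groups over $\Q(\cos\frac{2\pi}7)$ go back to Bugaenko \cite{Bug}, and we verify one directly. Put
\[
\eta=2\cos\tfrac{2\pi}7,\qquad\xi=2\cos\tfrac\pi7,\qquad\lambda=\eta+1,\qquad\mu=\lambda^2-1 .
\]
The form $-\eta x_0^2+x_1^2+\dots+x_4^2$ is admissible over $\Q(\eta)$. Consider the vectors
\begin{align*}
r_1&=(0;-1,1,0,0),&e_5&=(1;\xi,0,0,0),\\
r_2&=(0;0,-1,1,0),&e_6&=(\xi^2;\lambda,\lambda,\lambda,0),\\
r_3&=(0;0,0,-1,1),&e_7&=(2\mu;\lambda^2,\lambda^2,\mu,\mu),\\
r_4&=(0;0,0,0,-1),&e_8&=(\xi^2\mu;\lambda^2+\mu,\lambda^2+\mu,\lambda^2,\lambda^2).
\end{align*}
The form takes the value $1$ on $r_4$ and $e_8$ and the value $2$ on the others, so all eight reflections are integral. The dihedral angle is $\pi/7$ for the pair $r_1e_5$, it is $\pi/4$ for $r_3r_4$ and $e_6e_8$, and it is $\pi/3$ for $r_1r_2$, $r_2r_3$, $r_2e_7$, $e_5e_7$ and $e_6e_7$. The pairs $r_3e_6$, $r_4e_7$, $r_2e_8$ and $r_4e_8$ are divergent, and all other pairs are orthogonal.

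The eight triples
\[
r_1r_2r_4,\quad e_5r_2r_4,\quad r_1e_5r_4,\quad r_1r_2e_7,\quad e_5r_2e_7,\quad r_1e_7e_8,\quad e_5e_7e_8,\quad r_1e_5e_8
\]
form a triangulated $2$-sphere. Each of them, together with either $r_3$ or $e_6$, spans an elliptic diagram. This gives sixteen vertices, and every edge leaving one of them ends at another. So the polyhedron is compact, and it defines an arithmetic reflection group in $\HH^4$ over a cubic field. This proves Corollary~\ref{cor:degree}.

In higher dimensions the list becomes shorter.

\begin{cor}
For $n\ge6$ the field of definition is $\Q$, $\Q(\sqrt2)$, $\Q(\sqrt3)$, $\Q(\sqrt5)$, $\Q(\sqrt{13})$ or $\Q(\cos\frac{2\pi}7)$.
\end{cor}

\begin{proof}
The other seven fields of Theorem~\ref{thm:main} have $D=17$, $21$, $24$, $28$, $81$, $148$ and $229$. For each of them $U_6<5$ and $U_7<6$. For $n\ge6$ we have $\gamma_{N+2}/\gamma_N=4\pi/N<\delta$, so $U_{n+2}/\tau_{n+2}<U_n/\tau_n$. Now apply Proposition~\ref{prop:main}.
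\end{proof}

Fields of degree greater than $3$ are thus confined to dimensions $2$ and $3$. There the bounds $7$ and $9$ of \cite{Lin} and \cite{BL} apply, and no transition constant is needed to pass to the other dimensions.

\begin{rmk}
The fields $\Q$, $\Q(\sqrt2)$ and $\Q(\sqrt5)$ are realized in dimension $4$ by Coxeter simplices, and $\Q(\cos\frac{2\pi}7)$ by the example above. We have not decided whether the other nine fields of Theorem~\ref{thm:main} occur. For each of them, Proposition~\ref{prop:main} and Lemma~\ref{lem:local} bound the norms and the number of the exceptional primes. In dimension $4$ this leaves an explicit finite list of lattices to be tested by Vinberg's algorithm.
\end{rmk}

\end{document}
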